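# On the possible eigenvalues of Schrödinger operators with complex potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p>d\ge2$. We give a necessary and sufficient condition for a sequence that stays away from $0$ and $\infty$ to consist of eigenvalues of a Schrödinger operator with a complex potential in $L^p(\mathbb R^d)$. Both the positions and the multiplicities may be prescribed. As an application we find all Lieb–Thirring inequalities for such eigenvalues when $p>\frac d2+1$.

## 1 Introduction and Results

Let $H_V=-\Delta+V$ act in $L^2(\mathbb R^d)$, where $d\ge2$ and $V\in L^p(\mathbb R^d)$ is complex-valued, $p>\frac d2$. Outside $[0,\infty)$ the spectrum consists of isolated eigenvalues. We denote their sequence, repeated according to algebraic multiplicity, by $\sigma_d(H_V)$. Inclusions between sequences, cardinalities and zeros of functions are always understood with multiplicity. We write $\delta(\lambda)=\operatorname{dist}(\lambda,[0,\infty))$.

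The eigenvalues may accumulate at positive energies. For $p\ge2$, Demuth, Hansmann and Katriel [9] showed that a sequence of eigenvalues converging to such an energy satisfies $\sum\delta(\lambda_j)^{p+\tau}<\infty$ for all $\tau>0$. They asked whether the behaviour permitted by their bounds actually occurs. It is now known that $\tau=0$ is allowed, and that the exponent can be lowered when $p<d$; see [10, 12].

In the converse direction, Bögli [1] produced accumulation on $(0,\infty)$ for $p>d$. In the same range, Cuenin [8, Theorem 1] placed eigenvalues exponentially close to given points $\lambda_j$ in a narrow sector around $(0,\infty)$, under the hypothesis that
$$\sum_j|\lambda_j|^{d/2}\delta(\lambda_j)^{p-d}\log^d\big(|\lambda_j|/\delta(\lambda_j)\big)$$
is at most of order one. So the known necessary condition has exponent $p$, while the known sufficient condition for approximate placement has exponent $p-d$.

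We close this gap with a single condition that is necessary and sufficient for exact placement. It is stated in Subsection 1.1 and applied in Subsection 1.2.

### 1.1 A description of the possible eigenvalues

The sets
$$Q(t,n)=\{\lambda:\ \delta(\lambda)\ge t,\ |\lambda-nt|\le3t\},\qquad t\in2^{\mathbb Z},\ n=1,2,\dots,$$
cover $\mathbb C\setminus[0,\infty)$ with bounded overlap. For a sequence $Z$ in this domain put
$$N_Z(t)=\sup_{n\ge1}\frac{\#(Z\cap Q(t,n))}{(nt)^{d/2-1}},\qquad \mathcal E_p(Z)=\sum_{t\in2^{\mathbb Z}}t^{p-1}N_Z(t).$$
At each distance from the essential spectrum, only the most crowded box contributes.

**Theorem 1.** *Let $p>d\ge2$, and let $Z$ be a sequence in $\mathbb C\setminus[0,\infty)$ that is bounded and bounded away from $0$. There is $V\in L^p(\mathbb R^d)$ with $Z\subset\sigma_d(H_V)$ if and only if $\mathcal E_p(Z)<\infty$.*

This is immediate from the next two theorems, which are proved in Sections 3 and 4.

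**Theorem 2.** *If $d\ge2$ and $p>\frac d2+1$, then*
$$\mathcal E_p(\sigma_d(H_V))\le C(d,p)\int_{\mathbb R^d}|V|^p\,dx.$$

**Theorem 3.** *Let $p>d\ge2$, and let $Z$ be a sequence in $\{|\lambda|\le R\}\setminus[0,\infty)$. Put $Z_E=Z\cap\{E\le|\lambda|<2E\}$. If the right side below is finite, there is $V$ with $Z\subset\sigma_d(H_V)$ and*
$$\int_{\mathbb R^d}|V|^p\,dx\le C(d,p)\Big(\sum_{E\in2^{\mathbb Z}}\mathcal E_p(Z_E)+R^{p-d/2}\Big).$$

A sequence approaching a positive energy non-tangentially meets boundedly many boxes of each size. This gives the following consequence.

**Corollary 1.** *Let $p>d\ge2$, and let non-real numbers $\lambda_j$ converge to $E>0$, with $|\Re\lambda_j-E|\le C|\Im\lambda_j|$. Then $(\lambda_j)\subset\sigma_d(H_V)$ for some $V\in L^p$ if and only if $\sum_j|\Im\lambda_j|^{p-1}<\infty$.*

**Remark.** These results have the following limits.

(i) Our potentials may have eigenvalues outside $Z$. For unbounded sequences we prove only the necessary condition.

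(ii) For bounded sequences accumulating at $0$, the two conditions differ by at most one logarithm. Indeed, $\sum_EN_{Z_E}(t)\le C\log(4R/t)N_Z(t)$ for $t\le R$.

(iii) The criterion fails for $\frac d2<p<d$. Choose $\max(1,2p-d)<s<p$. By [10, Theorem 1.2] and [12], $\sum\delta(\lambda)^s$ converges over the eigenvalues in any annulus centred at $0$. Now take $\lfloor t^{1-s}\rfloor$ copies of $nt+it$ whenever $t\le1\le nt\le2$. This sequence has $\mathcal E_p<\infty$ and $\sum\delta(\lambda)^s=\infty$. We do not decide the case $p=d$.

### 1.2 Applications to Lieb–Thirring inequalities

Building on the sector bound of Frank, Laptev, Lieb and Seiringer [11] and on [9], Bögli [2] proved
$$\sum_{\lambda\in\sigma_d(H_V)}\frac{\delta(\lambda)^p}{|\lambda|^{d/2}}\,f\Big(\log\frac{|\lambda|}{\delta(\lambda)}\Big)\le C\int|V|^p\,dx\tag{1}$$
for $p\ge\frac d2+1$ and every positive, continuous, non-increasing, integrable $f$. The choice $f=1$ is impossible [4, 5], and integrability is necessary within this family of weights [3].

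For $p>\frac d2+1$, summing over the boxes shows that Theorem 2 contains (1). Away from $0$ and $\infty$ we can decide the matter for every weight, with no monotonicity, homogeneity or regularity assumption.

**Corollary 2.** *Let $d\ge2$ and $p>\frac d2+1$. Let $\Psi:\mathbb C\setminus[0,\infty)\to[0,\infty)$ vanish near $0$ and near $\infty$. The inequality*
$$\sum_{\lambda\in\sigma_d(H_V)}\Psi(\lambda)\le C\int|V|^p\,dx$$
*holds with some $C$ for all $V\in L^p$ if and only if*
$$\sup_{t\in2^{\mathbb Z}}\ t^{1-p}\sum_{n\ge1}\ \sup_{Q(t,n)}\Psi<\infty.\tag{2}$$

Theorem 2 uses the determinant method of [6, 9], together with the familiar splitting of $V$ into large and small values. Most of the work lies in Theorem 3. There we prescribe a fixed proportion of the number of eigenvalues suggested by Weyl's law. We construct an operator with that many simple eigenvalues, and with one strongly amplified wave that makes a weak potential act like a rank-one perturbation. This perturbation then moves the eigenvalues onto $Z$.

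Several ingredients have precedents:

- Moving eigenvalues by feedback is the pole placement of control theory [18], and degree arguments for inverse eigenvalue problems appear in [13].
- Potentials with one-sided Fourier transform are used in optics [15, 17].
- The explicit potential $U$ below is a complex KdV breather, cf. [16].
- Combining distant potentials is the method of [1, 8].

## 2 Preliminaries

The letters $C,c$ denote positive constants whose values may vary. We write $R_0(z)=(-\Delta-z)^{-1}$. The pairing $\langle f,g\rangle=\int fg$ is bilinear, and $f\otimes f$ is the operator $g\mapsto\langle f,g\rangle f$. Every $H_V$ is symmetric for this pairing.

### 2.1 Determinants and multiplicities

For $q\ge2$ and $q>\frac d2$, the estimate in [9, Section 4.1] gives
$$\|VR_0(z)\|_{\mathbf S_q}^q\le C\|V\|_q^q\,|z|^{d/2-1}\delta(z)^{1-q}.\tag{3}$$
The regularized determinant $f=\det_{\lceil q\rceil}(I+K)$ satisfies $\log|f|\le C\|K\|^q_{\mathbf S_q}$. If $\|K\|_{\mathbf S_q}\le\frac12$, it also satisfies $|f-1|\le C\|K\|^q_{\mathbf S_q}$.

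Outside $\sigma(H_V)$, the eigenvalues of $H_{V+W}$ are the characteristic values of $I+W(H_V-z)^{-1}$, with the same geometric and algebraic multiplicities. The algebraic multiplicities are the orders of the zeros of the determinant. The resolvent may be compressed to any set containing $\operatorname{supp}W$.

We also use the operator Rouché theorem. If $A,B$ are holomorphic families of the form identity plus compact, and $\|A^{-1}(B-A)\|<1$ on a circle, then they have equally many characteristic values inside. For these facts see [14, Chapter XI] and [10, Sections 3, 4].

### 2.2 Interpolation by rational functions

**Lemma 1.** *There is $c_0>0$ such that the following holds when $R$ is large and $R\le1/s\le R^d$. Let $Z\subset\{|\Re u|\le R+1,\ |\Im u|\le\frac1{10}\}$ have at most $c_0/s$ points in each vertical strip of width one. Let*
$$\Pi=\{ns\pm i/4:\ n\in\mathbb Z,\ |ns|\le2R\},$$
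*and let $|u_v-v|\le s^{10}$ for $v\in\Pi$. Then for each bounded holomorphic $X$ on $\{|\Re u|<2R+1,\ |\Im u|<0.38\}$ there are numbers $\rho_v$, with $|\rho_v|\le C\|X\|_\infty$, such that*
$$X(u)-\sum_{v\in\Pi}\frac{\rho_v}{u_v-u}$$
*vanishes on $Z$. They depend continuously on $X$ and $(u_v)$.*

*Proof.* Put
$$S(u)=\big(1-e^{2\pi i(u+i/4)/s}\big)\big(1-e^{-2\pi i(u-i/4)/s}\big),\qquad b(u)=\prod_{z\in Z}\tanh(u-z),$$
$$\omega(u)=\int_{-3R/2}^{3R/2}e^{-\cosh(u-x)}dx\Big/\int_{\mathbb R}e^{-\cosh x}dx.$$
For $|\Im u|\le\frac12$ we have $|b|\le1$ and $|\omega|\le C$. In this strip, $|1-\omega|\le e^{-1/s}$ for $|\Re u|\le5R/4$, and $|\omega|\le e^{-1/s}$ for $|\Re u|\ge7R/4$.

Let $\Gamma_0$ bound the rectangle $|\Re u|<5R/4$, $|\Im u|<\frac15$. For $j=1,2$ let $\Gamma_j$ bound the rectangle
$$|\Re u|<\max\Re\Pi+js/3,\qquad|\Im u|<\tfrac14+\tfrac j{20}.$$
On $\Gamma_0$ we have $|S-\omega|\le Ce^{-\pi/(10s)}$, and the density assumption gives $|b|\ge e^{-Cc_0/s}$. Inside $\Gamma_0$ define
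$$N(u)=\frac{b(u)}{2\pi i}\oint_{\Gamma_0}\frac{S(w)-\omega(w)}{b(w)(w-u)}\,dw.$$
This function vanishes on $Z$. It continues across $\Gamma_0$ as the same expression plus $S-\omega$. If $c_0$ is small, then $|N-S+\omega|\le e^{-1/(4s)}$ on $\Gamma_2$, and hence inside.

Now set
$$\Phi(u)=\frac{N(u)}{S(u)}\prod_{v\in\Pi}\frac{u-v}{u-u_v}.$$
Inside $\Gamma_2$ it vanishes on $Z$ and has at most simple poles at the $u_v$. Integration over $|u-v|=s/4$ shows that its residues are bounded. Between $\Gamma_1$ and $\Gamma_2$ we have $|S|\ge\frac12$, and $\omega/S$ is exponentially small in $1/s$. Hence $\Phi=1+O(s^7)$ there.

For $Y$ bounded and holomorphic inside $\Gamma_2$, let $P[Y]$ be the sum of the principal parts of $\Phi Y$. Outside $\Gamma_1$,
$$P[Y](u)=\frac1{2\pi i}\oint_{\Gamma_1}\frac{(\Phi(w)-1)Y(w)}{u-w}\,dw.$$
By the maximum principle, $Y\mapsto\Phi Y-P[Y]$ differs from the identity by $O(s^5)$ in the supremum norm. Solve $\Phi Y-P[Y]=X$ by a Neumann series. Then $X+P[Y]=\Phi Y$ has the required properties. ∎

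### 2.3 Combining potentials

We say that a bounded, compactly supported $V$ *realizes* a finite sequence $Z$ if $Z\subset\sigma_d(H_V)$ and every point of $Z$ has geometric multiplicity one.

**Lemma 2.** *Let $p>\frac d2$, let $V_j$ realize $Z_j$, and suppose that $\sum\|V_j\|_p^p<\infty$. Then there is $V$ with $\|V\|_p^p\le2\sum\|V_j\|_p^p$ such that $\sigma_d(H_V)$ contains the concatenation of the $Z_j$.*

*Proof. Step 1: moving eigenvalues.* Let $V$ be bounded with support inside an open ball $B$. Let $\Lambda$ be a finite set of geometrically simple eigenvalues, with algebraic multiplicities $m_\lambda$. For small $W\in L^\infty(B)$, let $\mathcal S(W)$ be the vector of power sums
$$\sum_{\lambda'}(\lambda'-\lambda)^j,\qquad\lambda\in\Lambda,\ 1\le j\le m_\lambda,$$
where $\lambda'$ runs over the eigenvalues of $H_{V+W}$ near $\lambda$. This vector determines those eigenvalues and is holomorphic in $W$. The components of $d\mathcal S(0)W$ are $j\operatorname{tr}\big((H_V-\lambda)^{j-1}P_\lambda W\big)$, where $P_\lambda$ is the Riesz projection.

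Write $m=m_\lambda$. By symmetry there is a Jordan chain $u_0,\dots,u_{m-1}$ with $P_\lambda=\sum_{a+b=m-1}\langle u_a,\cdot\rangle u_b$. Put $u(z)=\sum_a(z-\lambda)^au_a$. The above trace is the integral of $W$ against the Taylor coefficient of order $m-j$ of $u(z)^2$.

We claim that all these coefficients, together with $\psi^2$ for any one eigenfunction $\psi$ whose eigenvalue is in $\sigma_d(H_V)\setminus\Lambda$, are linearly independent on $B$.

Modulo $(z-\lambda)^m$ we may replace $u(z)$ by $-R_0(z)Vu(z)$. A linear relation on $B$ extends to the exterior by real analyticity. Along a ray $x=r\theta$, Hankel asymptotics give
$$-R_0(z)Vu(z)=e^{ikr}r^{(1-d)/2}\big(a(z,\theta)+O(1/|r|)\big),\qquad k^2=z,\ \Im k>0.$$
This remains valid after continuation to large complex $r$ with $|\arg r|\le\pi$, because $-\pi<\arg(kr)<2\pi$.

The analytic function $a(\lambda,\cdot)$ is not identically zero. Otherwise expansion in spherical harmonics and unique continuation would give $u_0=0$. Choose $\theta$ at which none of the finitely many amplitudes vanishes. The Taylor coefficient of order $l$ is then asymptotic to a nonzero multiple of $r^{l+1-d}e^{2ikr}$. For a suitable $\arg r$, one term of any nontrivial relation dominates all the others. This proves the claim. In particular, $\mathcal S$ is a submersion.

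*Step 2: removing unwanted eigenvalues.* Suppose that $V$ realizes $Z$. By Step 1, an arbitrarily small perturbation makes the algebraic multiplicities exactly those of $Z$. The nearby potentials with this property form the manifold $\{\mathcal S=0\}$.

Fix $\lambda\notin Z\cup[0,\infty)$. We claim that $\lambda$ is not an eigenvalue on an open dense part of this manifold. Otherwise its eigenspace has constant positive dimension on some open part. Differentiation then gives $\int W\psi^2=0$ for every eigenfunction $\psi$ and every tangent vector $W$, contrary to Step 1.

*Step 3: two potentials.* By Step 2 we may assume that, for $j=1,2$, the multiplicities of $H_{V_j}$ at the points of $Z_1\cup Z_2$ are exactly those of $Z_j$. Restrict $W_j$ to a finite-dimensional space on which the corresponding map $\mathcal S_j$ is locally biholomorphic. Consider
$$V_1+W_1+(V_2+W_2)(\cdot-R\theta).$$
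As $R\to\infty$, its Birman–Schwinger operator converges to the direct sum of the two separate ones. Its power sums at the points of $Z_1\cup Z_2$, up to the combined multiplicities, therefore converge uniformly for small $(W_1,W_2)$. The limit is a holomorphic map between spaces of equal dimension with an isolated zero at the origin. By Rouché's theorem in several variables, the power sums vanish at some $(W_1,W_2)$, which tends to zero as $R\to\infty$. This gives the desired algebraic multiplicities.

Geometric simplicity needs checking only at a common point $\lambda=k^2$. Let $u_j$ be the eigenfunctions of $H_{V_j}$ and $a_j$ their amplitudes. Choose $\theta$ so that $a_1(\theta)a_2(-\theta)\ne0$ at all common points. The restrictions $f_1,f_2$ of an eigenfunction to the two balls satisfy
$$\big(I+R_0(\lambda)(V_2+W_2)\big)f_2=-K_Rf_1,\qquad \|K_R\|=O(|\varepsilon_R|),$$
where $K_R$ is the off-diagonal block and $\varepsilon_R=e^{ikR}R^{(1-d)/2}$.

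If the eigenspace had dimension at least two, we could normalize $(f_1,f_2)$ with $f_2$ orthogonal to $u_2$. Then $f_2=O(|\varepsilon_R|)$, and along a subsequence $f_1$ tends to a nonzero multiple of $u_1$. Pair the equation with $V_2u_2$. The left side is $o(|\varepsilon_R|)$. The right side is $\varepsilon_R\big(c'a_1(\theta)a_2(-\theta)+o(1)\big)$ with $c'\neq0$, a contradiction.

*Step 4: the limit.* Add the $V_j$ successively, with disjoint supports and with corrections that are summably small in $L^p$. The potentials converge in $L^p$, so the resolvents converge in norm. The algebraic multiplicity at a fixed point cannot decrease in the limit. ∎

**Lemma 3.** *Each point of a compact subset of $\mathbb C\setminus[0,\infty)$ is realized by a potential whose size and support are bounded uniformly on that set.*

*Proof.* Choose a real, bounded, compactly supported $U_0$ for which $-1$ is a simple eigenvalue. The numerical range of $-\Delta+(\lambda+1)1_{|x|<R}$ stays away from $\lambda$, uniformly in $R$. Relative to this operator, the Birman–Schwinger operator of $U_0$ converges in norm to $U_0R_0(z-\lambda-1)$ for $z$ near $\lambda$.

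Hence the potential $U_0+(\lambda+1)1_{|x|<R}$ has a simple eigenvalue $z_R(\lambda)$, holomorphic in $\lambda$, and $z_R(\lambda)\to\lambda$ locally uniformly. Rouché's theorem and compactness finish the proof. ∎

## 3 Proof of the eigenvalue inequality

We prove Theorem 2. Fix $\frac d2+1<q<p$ and $1<\beta<q-\frac d2$. It is enough to show that
$$N_{\sigma_d(H_V)}(t)\le Ct^{1-q}\int_{|V|>t/8}|V|^q\,dx.\tag{4}$$
Indeed, multiplying by $t^{p-1}$ and summing over $t$ then gives the theorem.

Write $V=V_1+V_2$ with $V_2=V1_{|V|>t/8}$. For $\delta(z)\ge t/4$ we have $\|V_1R_0(z)\|\le\frac12$, so (3) also holds for $K(z)=V_2(H_{V_1}-z)^{-1}$. Put $f=\det_{\lceil q\rceil}(I+K)$.

Take $\lambda_0\in Q(t,n)$. Let $x_0$ be its nearest point in $[0,\infty)$, and let $\nu$ be the unit vector from $x_0$ to $\lambda_0$. For $\Re\zeta\ge0$ set
$$z(\zeta)=x_0+\nu t\big(\tfrac12+\zeta^{1/\beta}\big).$$
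Convexity of $[0,\infty)$ gives $\delta(z)\ge t(\frac12+c|\zeta|^{1/\beta})$. Also $|z|\le Cnt(1+|\zeta|)^{1/\beta}$. With $\alpha=(q-\frac d2)/\beta>1$, we obtain
$$\log|f(z(\zeta))|\le C\|V_2\|_q^q(nt)^{d/2-1}t^{1-q}(1+|\zeta|)^{-\alpha}.$$
Moreover $f(z(\zeta))=1+O(|\zeta|^{-\alpha})$ at infinity. Carleman's formula for the zeros $\zeta_j$ therefore yields
$$\sum_j\Re\zeta_j=\frac1{2\pi}\int_{\mathbb R}\log|f(z(iy))|\,dy\le C\|V_2\|_q^q(nt)^{d/2-1}t^{1-q}.$$
Each eigenvalue within distance $ct$ of $\lambda_0$ contributes at least a positive constant to the left side. Boundedly many such discs cover $Q(t,n)$, and (4) follows. ∎

## 4 Proof of the existence theorem

Theorem 3 rests on the following finite version.

**Lemma 4.** *There are $K\ge1$ and $C,c_1,c_2,h_0>0$, depending only on $d$, with the following property. Let $0<h<h_0$ and $\ell=\log(1/h)$. Suppose that*
$$Z\subset\big\{|\Re\lambda-d|\le c_1,\ \ |\Im\lambda-(dK-\tfrac12)h|\le h/10\big\}\tag{5}$$
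*has at most $c_2h^{1-d}\ell^d$ points in each vertical strip of width $h$. Then $Z$ is realized by a potential with $|V|\le Ch$, supported in a ball of radius $C\ell/h$.*

### 4.1 Proof of Lemma 4

Put $T=20d\ell/h$ and $Z'=Z-idKh$. A quantity is *tempered* if it is $O(h^{-N})$ for some $N$, and *negligible* if it is $O(h^N)$ for every $N$. Constants $C,c$ depend only on $d$ unless other parameters are displayed. All assertions are uniform in $Z$, and hold once $h$ is small in terms of the fixed parameters.

We use a small constant $\epsilon\le1/(10d^2)$ and a large constant $K_1>2d+1$, both fixed in Subsection 4.1.2. Put
$$\mathcal R=\{\epsilon/2\le\Re w\le d+2,\ |\Im w|\le K_1h\}.$$
For energies in $\mathcal R$ and potentials of size $O(h)$, transfer matrices over intervals of length $O(T)$ are tempered, by Gronwall's inequality.

#### 4.1.1 Mirrors

Choose a smooth function $\beta:\mathbb R\to[\frac1{4d},2d]$ with
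$$\beta(x)=\begin{cases}\frac1{4d},&|x-1|\le\epsilon/8,\\ \frac1{4d}+\frac14,&3\epsilon/8\le|x-1|\le5\epsilon/8,\\ 2d,&|x-1|\ge3\epsilon/4.\end{cases}$$
Choose $\chi\in C_c^\infty(1-2\epsilon,1+2\epsilon)$ with $0\le\chi\le1$ and $\chi=1$ on $[1-\epsilon,1+\epsilon]$. Put
$$\sigma=\frac{2\pi}T,\qquad m=\Big\lfloor\frac{\epsilon}{100d\sigma}\Big\rfloor,\qquad T_\nu^0=\frac T{1+m^{-\nu}}\quad(1\le\nu<d),\qquad T_d^0=T.$$
Numbers $T_\nu$ with $|T_\nu-T_\nu^0|\le h^{20d}$ will be selected in Lemma 6.

Let $g_\nu^0=\chi e^{-hT_\nu^0\beta/2}$. Its $j$-th derivative is $O(\ell^j)$. Restricting its Fourier inversion integral to frequencies of size at most $h^{-1/2}$ gives an entire function $g_\nu$. For $y=O(h)$ and every $N$,
$$g_\nu(x+iy)=\sum_{j<N}\partial^jg_\nu^0(x)\frac{(iy)^j}{j!}+O(h^{N/2-1}),\tag{6}$$
and likewise for derivatives. Define $r_\nu(w)=g_\nu(w)e^{iT_\nu w/2}$.

**Lemma 5.** *There is $q_\nu$ supported in $[0,T]$, with $|q_\nu|\le h^2$, such that the following holds for $w=k^2\in\mathcal R$, $\Re k>0$. The solutions of $-u''+q_\nu u=wu$ that equal $e^{-iky}$ and $e^{iky}$ for $y\le0$ equal, for $y\ge T$,*
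$$e^{-iky}\qquad\text{and}\qquad e^{iky}-r_\nu(w)e^{-iky},$$
*up to negligible errors in the coefficients.*

*Proof.* First let $k>0$. Consider $q(y)=\int\tilde q(s)e^{-2isy}ds$, with $\tilde q\in C_c^\infty(\frac12,\infty)$ and $\|q\|_1$ small. Multiplication by $q$ strictly lowers frequencies. The Born series therefore gives transmission coefficient $1$ and no reflection of $e^{-iky}$. The reflection coefficient $r$ of $e^{iky}$ satisfies
$$\frac{2ik}\pi r=\tilde q(k)+\sum_{n\ge2}\int_{S_n=k}\frac{\tilde q(s_1)\cdots\tilde q(s_n)}{\prod_{j<n}4S_j(k-S_j)}\,ds_1\cdots ds_{n-1},$$
where $S_j=s_1+\dots+s_j$.

Multiply the nonlinear terms by a smooth compactly supported cutoff equal to one for $0\le k\le d+3$. Finitely many terms remain. Their denominators are at least one, so they are multilinear convolutions with Schwartz kernels independent of $h$.

We solve the resulting equation with $r=g_\nu^0(k^2)e^{iT_\nu k^2/2}$. The nonlinear terms at $k$ involve only $\tilde q$ on $[\frac12,k-\frac12]$, so iteration terminates after a bounded number of steps. The first iterate is $O(h^{5/2})$. By non-stationary phase it is $O(h^N(1+|y|)^{-N})$ outside $[T/4,3T/4]$, for every $N$. The solution thus has the same size, and the same decay outside $[0,T]$. Restricting it to $[0,T]$ changes the scattering coefficients negligibly.

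This proves the assertion for real $w\in[\epsilon/4,d+3]$. The errors are holomorphic and tempered for $|\Im w|\le2K_1h$. The two-constants theorem, applied in half-discs of radius $2K_1h$, makes them negligible on $\mathcal R$. ∎

For $w\in\mathcal R$ with $|\Re w-1|\le\epsilon$, formula (6) gives $r_\nu^2=e^{i\Theta}$, where $\Theta$ is holomorphic and
$$\Theta(w)=T_\nu w+ihT_\nu^0\beta(\Re w)+O(h\ell),\qquad\Theta'=T_\nu+O(\ell),\qquad\Theta''=O(\ell^2).$$
The first error is negligible above the intervals where $\beta$ is constant. For integers $n$ with $|\sigma n-1|\le0.9\epsilon$, define $\mu_{\nu,n}$ by $\Theta(\mu_{\nu,n})=2\pi n$. These points have negative imaginary part, and
$$\mu_{\nu,n}-\mu_{\nu,n'}=\sigma(n-n')(1+O(h)).\tag{7}$$
If $|\Re w-1|\ge3\epsilon/4$ and $\Im w\ge-dh$, then $r_\nu=o(1)$. Consequently,
$$|1-r_\nu(w)^2|\ge c\min\big(1,\,T\min_n|w-\mu_{\nu,n}|\big)\qquad(w\in\mathcal R,\ \Im w\ge-dh).\tag{8}$$
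For $\mathbf n=(n_1,\dots,n_d)$ put $\lambda_{\mathbf n}=\sum_\nu\mu_{\nu,n_\nu}$.

**Lemma 6.** *The $T_\nu$ can be chosen so that:*

*(a) the $\lambda_{\mathbf n}$ have distance at least $h^{30d}$ from one another and from $Z'$;*

*(b) for every $x\in\sigma m^{1-d}\mathbb Z$ with $|x-d|\le\epsilon/20$, each of $x-ih/4$ and $x-3ih/4$ is within $h^{20d}$ of some $\lambda_{\mathbf n}$.*

*Proof.* (a) We have $\partial\mu_{\nu,n}/\partial T_\nu=-\mu_{\nu,n}/\Theta'(\mu_{\nu,n})$ and $(w/\Theta')'=T^{-1}(1+o(1))$. By (7), the real part of each difference in question has derivative of modulus at least $cT^{-2}$ with respect to some $T_\nu$. There are $O(T^{2d})$ differences. The proportion of bad parameters is therefore $O(T^{2d+2}h^{10d})=o(1)$.

(b) Where $\beta$ is constant,
$$\mu_{\nu,n}=2\pi n/T_\nu^0-ih\beta+o(h^{20d}).$$
The real parts of the main terms add up to
$$\sigma\Big(\sum_{\nu\le d}n_\nu+\sum_{\nu<d}n_\nu m^{-\nu}\Big).$$
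Let each $n_\nu$, $\nu<d$, run through $m$ consecutive integers near $1/\sigma$. The second sum then takes every value in $m^{1-d}\mathbb Z$ modulo one. So we can choose $n_d$ to make the total equal to $x$, and then $|\sigma n_d-1|\le\epsilon/10$. The imaginary parts add up to $-h/4$.

For $-3h/4$, centre $\sigma n_1$ at $1+\epsilon/2$ instead. This puts $\sigma n_d$ within $\epsilon/10$ of $1-\epsilon/2$. ∎

#### 4.1.2 The one-dimensional operators

Put $e_*=1+\frac1{2(d-1)}$, and write $\xi=\alpha+i\kappa=\sqrt{e_*+idh}$. The Wronskian of $\cos\xi y$ and $\sin\bar\xi y$ is
$$\mathcal W(y)=\alpha\cosh2\kappa y-i\kappa\cos2\alpha y.$$
Set $U=-2(\mathcal W'/\mathcal W)'$. Both $|U|$ and $|\mathcal W'/\mathcal W|$ are at most $C_0h$, with $C_0=C_0(d)\ge1$.

By Crum's formula [7], the equation $-u''+Uu=k^2u$ has the solutions $\psi_\pm=e^{\pm iky}M(y,\pm k)$, where
$$M(y,k)=\alpha^2-\kappa^2-k^2-ik\frac{\mathcal W'}{\mathcal W}+\frac{\mathcal W''}{2\mathcal W}.$$
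For $\pm y>0$,
$$M(y,k)=M_\pm(k)+O(e^{-2\kappa|y|}),\qquad M_\pm(k)=\alpha^2-(k\pm i\kappa)^2,\tag{9}$$
and $\partial_yM=O(e^{-2\kappa|y|})$.

Fix $K=d(C_0+2)$. Let $A_2\ge A_1$ be large, and put $D_\nu=A_1T$ for $\nu<d$ and $D_d=A_2T$. Choose a smooth $\phi:\mathbb R\to[0,1]$ equal to one on $(-\infty,0]$ and to zero on $[1,\infty)$. Define $B_\nu=-\partial_y^2+b_\nu$, where:

- $b_\nu=-iKh$ for $y>0$ and for $y<-3T-2D_\nu$.
- $b_\nu=-i(d-1)h$ on $J_\nu=[-3T-2D_\nu,-3T]$. If $\nu<d$, we add on $J_\nu$ the function $U$, centred at the midpoint.
- On $[-3T,0]$,
$$b_\nu(y)=q_\nu(y+\tfrac32T)+q_\nu(-y-\tfrac32T)-i(d-1)h\,\phi(h(y+3T))-iKh\,\phi(-hy).$$

The two mirrors create eigenvalues near the $\mu_{\nu,n}$, and $U$ creates one more. The long interval $J_d$ serves as an amplifier.

The restriction of $U$ to $J_\nu$ is the derivative of a function bounded by $2C_0h$. Integration by parts shows that the numerical range of $B_\nu$ satisfies
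$$\Im w\le Ch(h+|\Re w|)^{1/2},$$
with $C$ independent of $\epsilon$. We can therefore fix $\epsilon$ and $K_1$ so that it lies in the set
$$\Re w\ge-Ch,\qquad|\Im w|\le(K_1-1)h,\qquad\Im w\le h/200\ \text{ if }\Re w\le2\epsilon.\tag{10}$$

Put $k=k(w)=\sqrt{w+iKh}$, and let $w\in\mathcal R$ with $\Im w\ge-dh$. The solution decaying at $-\infty$ has the form $\mathsf ae^{-iky}+\mathsf be^{iky}$ for $y\ge0$. The eigenvalues are the zeros of $\mathsf a$. With $\varrho_\nu=\mathsf b/\mathsf a$, the resolvent kernel for $y,y'\ge0$ is
$$\frac i{2k}\Big(e^{ik|y-y'|}+\varrho_\nu(w)e^{ik(y+y')}\Big).\tag{11}$$
Continuing the solutions to the left, we get $\|(B_\nu-w)^{-1}\|\le h^{-C(A_2)}(1+|\varrho_\nu|)$.

At a simple eigenvalue $\mu$, let $f$ be the eigenfunction equal to $e^{ik(\mu)y}$ for $y\ge0$. The Riesz projection is $c_\mu f\otimes f$, where
$$c_\mu=\frac1{\langle f,f\rangle}=-\frac i{2k(\mu)}\operatorname{Res}_\mu\varrho_\nu.\tag{12}$$

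Choose $\theta\in[0.01,0.02]$ so that the line $\Im w=(1-d+\theta)h$ has distance at least $2h^3$ from all $\mu_{\nu,n}$. Let $\mathcal R'$ be the part of $\mathcal R$ on or above this line. We write $\vartheta$ for bounds of the form $h^{cA_1-C}$.

**Lemma 7.** *(a) The spectrum of $B_\nu$ in $\mathcal R'$ consists of algebraically simple eigenvalues. There is one within $\vartheta$ of each $\mu_{\nu,n}\in\mathcal R'$; we call these ordinary. For $\nu<d$ there is one more, $\mu_\nu^*$, within $\vartheta$ of $e_*+ih$.*

*(b) At points of $\mathcal R'$ with distance at least $h^3$ from the eigenvalues, $|\varrho_\nu|\le h^{-C}$. All these eigenvalues have $|c_\mu|\le h^{-C}$. The ordinary ones have $|c_\mu|\ge h^C$, and $|c_{\mu_\nu^*}|\ge h^{C(A_1)}$.*

*(c) Let $w\in\mathcal R$, $|\Re w-\frac12|\le\frac14$ and $\Im w\ge-dh$. Then $w\notin\sigma(B_d)$, and $\varrho_d(w)$ is tempered. If also $\Im w\le(1-d-0.05)h$, then $|\varrho_d(w)|\ge h^{C-cA_2}$.*

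*Proof.* Put $k_1=\sqrt{w+i(d-1)h}$. At either end of $J_\nu$, express Cauchy data in the basis $e^{-ik_1y},e^{ik_1y}$ centred at that end. At the left end the decaying solution has coefficients $(1,\gamma)$, where $\gamma=(k_1-k)/(k_1+k)$ and $|\gamma|\asymp h$. Let $(\mathsf a',\mathsf b')$ be its coefficients at the right end, divided by $e^{-2ik_1D_\nu}$. Then
$$(\mathsf a',\mathsf b')=\begin{cases}(1,\ \gamma e^{4ik_1D_d}),&\nu=d,\\ \big(M_-(k_1)/M_+(k_1),\ 0\big)+O(\vartheta),&\nu<d,\ w\in\mathcal R'.\end{cases}\tag{13}$$

To obtain the second line, expand the solution in $\psi_\pm$ and use (9) and $\Im k_1\ge ch$. The Wronskian of $\psi_\pm$ has modulus $|2k_1M_+M_-|\ge ch^2$ outside the disc $|k_1-\xi|<\kappa/2$. The estimate extends into this disc by the maximum principle.

The two transitions containing $\phi$ vary smoothly on the scale $1/h$ and have no turning points. In the WKB solutions $\exp\int\sum_{j<N}h^j\phi_j(hy)\,dy$, the terms with $j\ge1$ vanish where the potential is constant. The transfer matrices of the transitions are thus diagonal up to negligible errors. Applying Lemma 5 to the two mirrors gives
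$$\binom{\mathsf a}{\mathsf b}=\left[\mathsf D\begin{pmatrix}1-r_\nu^2&-r_\nu\\ r_\nu&1\end{pmatrix}\mathsf D'+\text{negligible}\right]\binom{\mathsf a'}{\mathsf b'}.\tag{14}$$
Here $\mathsf D,\mathsf D'$ are holomorphic diagonal matrices. They and their inverses are bounded by $h^{-C}$.

On $\mathcal R'$ it follows that, up to nonvanishing factors with such bounds,
$$\mathsf a=(1-r_\nu^2)\mathsf a'+O(\vartheta),\qquad\mathsf b=r_\nu\mathsf a'+O(\vartheta).$$
The function $M_-(k_1)/M_+(k_1)$ has a single zero there, which is simple and lies at $w=e_*+ih$. Rouché's theorem, (8) and (12) now give (a), and all of (b) except its last bound. That bound follows from $\|f\|\le h^{-C(A_1)}$.

In the region of (c), $r_d$ is negligible. So (c) follows directly from (13) and (14). ∎

#### 4.1.3 The potential $V_0$

Fix $c_1\le\epsilon/100$ with $c_1K$ sufficiently small. Let $\Delta_{\mathbf n}$ be the disc of radius $h^{31d}$ about $\lambda_{\mathbf n}$. Put
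$$\Omega_0=\{|\Re z-d|<4c_1,\ -0.95h<\Im z<\sqrt h\},$$
$$\Omega_1=\{|\Re z-d|<3c_1,\ -0.9h<\Im z<-0.1h\}.$$
We move the sides of these rectangles by at most $h^2$ so that they miss the doubled discs.

**Lemma 8.** *Given $A\ge1$ and large $N$, there is $V_0$ with $|V_0|\le Ch$, supported in a ball of radius $C(A,N)T$, with the following properties. The spectrum of $H_{V_0}-idKh$ in $\Omega_0$ consists of simple eigenvalues $\lambda_{\mathbf n}'=\lambda_{\mathbf n}+O(h^N)$. The compression of its resolvent to $L^2([0,AT]^d)$ is*
$$G(z)=\tau(z)\,e(z)\otimes e(z)+G_1(z),\qquad G_1(z)=\sum_{\lambda_{\mathbf n}\in\Omega_0}\frac{p_{\mathbf n}\otimes p_{\mathbf n}}{\lambda_{\mathbf n}'-z}+G_2(z),$$
*where $\tau,e,G_2$ are holomorphic in $\Omega_0$ and:*

*(a) $\|G_2\|\le h^{-C}$ on $\Omega_0$, and $|\tau|\ge h^{-N}$ on $\Omega_1$;*

*(b) $p_{\mathbf n}=c_{\mathbf n}\exp\big(i\sum_\nu k(\mu_{\nu,n_\nu})x_\nu\big)+O(h^N)$ in $L^2$, with $h^C\le|c_{\mathbf n}|\le h^{-C}$;*

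*(c) with $\mu_\nu^*=e_*+ih+O(h^N)$ and $k_*(z)=k\big(z-\sum_{\nu<d}\mu_\nu^*\big)$,*
$$e(z)=\exp\Big(i\sum_{\nu<d}k(\mu_\nu^*)x_\nu+ik_*(z)(x_d-1/h)\Big).$$

*The exponents $C$ do not depend on $A$ or $N$.*

*Proof.* We first treat $B=\sum_\nu B_\nu$, where $B_\nu$ acts in $x_\nu$. Let $\Gamma$ be the boundary of the region
$$\Re w\ge-\epsilon,\qquad-2-\Re w\le\Im w\le Y(\Re w),$$
where
$$Y(x)=\begin{cases}h/100,&x\le\epsilon,\\(1-d+\theta)h,&\epsilon<x<d+1,\\2+x,&x\ge d+1.\end{cases}$$
By (10), the spectrum of $B_\nu$ outside this region consists of the eigenvalues in Lemma 7(a). Let $dP_\nu$ be the measure $(2\pi i)^{-1}(w-B_\nu)^{-1}dw$ on $\Gamma$, plus the Riesz projections as point masses at these eigenvalues. Then $e^{-sB_\nu}=\int e^{-sw}dP_\nu(w)$ for $s>0$. A Laplace transform gives, for large negative $z$,
$$(B-z)^{-1}=\int\frac{dP_1(w_1)\cdots dP_d(w_d)}{w_1+\dots+w_d-z}.\tag{15}$$
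By (10), (11) and Lemma 7, the density of $dP_\nu$ on $\Gamma$ has norm at most $h^{-C(A_2)}/(1+|w|)$. After compression to $[0,\infty)$ the bound is $h^{-C}/(1+|w|)$.

Two groups of terms in (15) matter. Those in which every $w_\nu$ is an ordinary eigenvalue give the poles and the vectors in (b). Those in which $w_\nu=\mu_\nu^*$ for all $\nu<d$ sum to the product of the corresponding projections with $(B_d+\sum\mu_\nu^*-z)^{-1}$.

Since $d-(d-1)e_*=\frac12$, Lemma 7(c) applies to this last resolvent, and (10) applies above $\mathcal R$. By (11), its reflected part contributes $\tau\,e\otimes e$, where
$$\tau(z)=\frac{i\,e^{2ik_*(z)/h}}{2k_*(z)}\,\varrho_d\Big(z-\sum_{\nu<d}\mu_\nu^*\Big)\prod_{\nu<d}c_{\mu_\nu^*}.$$
Its other part is bounded by $h^{-C}$. Choose $A_1$ so large that all errors $\vartheta$ are sufficiently small. Then choose $A_2$ so that $|\tau|\ge h^{-N}$ on $\Omega_1$.

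Every remaining tuple $(w_\nu)$ falls under one of three cases.

1. Some $\Re w_\nu\ge d+1$. Then $\Re\sum w_\nu\ge d+\frac12$.
2. Otherwise, some $w_\nu$ has $\Im w_\nu\le(1-d+\theta)h$. At most $d-2$ of the others are exceptional eigenvalues $\mu^*$, so $\Im\sum w_\nu\le-0.96h$.
3. Otherwise, each $\Re w_\nu$ is within $\epsilon$ of $0$, $1$ or $e_*$, and not all are near $1$. Then $|\Re\sum w_\nu-d|\ge1/(3d)$.

In each case $|\sum w_\nu-z|\ge ch(1+\sum|w_\nu|)$ for $z$ in or above $\Omega_0$. The remaining integrals therefore converge absolutely, and (15) continues into $\Omega_0$ from above. This proves the stated decomposition for $B$. It also shows that the full resolvent of $B$ is tempered outside the discs.

It remains to cut off the potential $v=\sum_\nu(b_\nu(x_\nu)+iKh)$. Choose a cube $\mathcal B=[-A_3T,A_3T]^d$, with $A_3\ge A$ and $A_3\ge3+2A_2$. Outside $\mathcal B$ at least one summand vanishes, so there
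$$\Im v\le(d-1)(K+C_0)h\le(dK-2)h.$$
Let $V_0$ be the restriction of $v$ to $[-A_4T,A_4T]^d$.

At the energy $z+idKh$, $z\in\Omega_0$, the operators with potentials $v1_{\mathcal B^c}$ and $V_01_{\mathcal B^c}$ have resolvents bounded by $1/h$. A bound $C/h$ survives conjugation by exponential weights with gradient at most $ch$ (the Combes–Thomas argument). Hence the compressions $\mathcal G,\mathcal G'$ of these resolvents to $\mathcal B$ satisfy
$$\|\mathcal G-\mathcal G'\|\le h^{cA_4-C(A_3)}.$$

On $L^2(\mathcal B)$, the operator $(I+\mathcal Gv)^{-1}=I-1_{\mathcal B}(B-z)^{-1}v$ is tempered outside the discs. If $A_4$ is large, the operator Rouché theorem gives exactly one simple eigenvalue of $H_{V_0}-idKh$ in each disc, and there are no others in $\Omega_0$. Outside the discs, the compressed resolvents $(I+\mathcal Gv)^{-1}\mathcal G$ and $(I+\mathcal G'v)^{-1}\mathcal G'$ differ by as high a power of $h$ as we wish. Integration over the circles transfers this estimate to the poles and their symmetric rank-one residues. The maximum principle transfers it to $G_2$. ∎

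#### 4.1.4 The function $F(z)$

We perturb $V_0$ by $W=W_1+W_2$, depending continuously on
$$\zeta=(\zeta_{\mathbf n})_{\lambda_{\mathbf n}\in\Omega_1},\qquad|\zeta_{\mathbf n}|\le a=h^{N_2}.$$
Put $\zeta_{\mathbf n}=0$ for the other poles in $\Omega_0$. The term $W_1$ sets the residues of a scalar function $F$, and $W_2$ cancels its regular part to accuracy $h^{N_1}a^2$. The parameters will be chosen in the order $N_1,A,N_2,N$.

*Construction of $W_1$.* We seek $W_1$, linear in $\zeta$, with
$$\langle W_1e(\lambda'_{\mathbf n}),p_{\mathbf n}\rangle=\zeta_{\mathbf n}\quad(\lambda_{\mathbf n}\in\Omega_0),\qquad\|W_1\|_\infty\le h^{-C}a.\tag{16}$$
Up to an error $O(h^{N-C})$ and a factor of modulus between $h^C$ and $h^{-C}$, the product $e(\lambda_{\mathbf n}')p_{\mathbf n}$ is $e^{i\eta_{\mathbf n}\cdot x}$, where
$$(\eta_{\mathbf n})_\nu=k(\mu_{\nu,n_\nu})+k(\mu_\nu^*)\quad(\nu<d),\qquad(\eta_{\mathbf n})_d=k(\mu_{d,n_d})+k_*(\lambda_{\mathbf n}).$$
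As a function of the $\mu_{\nu,n_\nu}$, this vector has a bounded triangular Jacobian. Its entries are real up to $O(h)$, and the real parts of its diagonal entries are bounded below by a positive constant. By (7),
$$|\eta_{\mathbf n}-\eta_{\mathbf n'}|\ge c|\mathbf n-\mathbf n'|/T,\qquad|\Im(\eta_{\mathbf n}-\eta_{\mathbf n'})|\le Ch|\mathbf n-\mathbf n'|/T.$$

Take $\varphi\in C_c^\infty((1,2)^d)$ with integral one, put $L=A_0T$, and set
$$W_1=L^{-d}\varphi(x/L)\sum_{\mathbf n}\alpha_{\mathbf n}e^{-i\eta_{\mathbf n}\cdot x}.$$
The matrix taking $(\alpha_{\mathbf n})$ to $(\int W_1e^{i\eta_{\mathbf n}\cdot x})$ has ones on its diagonal. For every $j$, its other entries are bounded by
$$C(j)\,(A_0|\mathbf n-\mathbf n'|)^{-j}\,e^{CA_0h|\mathbf n-\mathbf n'|}.$$
For $|\mathbf n-\mathbf n'|\le h^{-1/2}$ the exponential is at most two. The remaining entries are negligible, because $|\mathbf n-\mathbf n'|\le CT$.

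For a large $A_0=A_0(d)$, the matrix is thus within $\frac12$ of the identity on $\ell^\infty$. Hence (16) is solvable if $A\ge2A_0$ and $N$ is large.

Moreover, $\int W_1e(z)^2$ is negligible for $z\in\Omega_1$. Indeed, its frequencies in $x_d$ have real parts close to $2^{-1/2}-1\ne0$, and all imaginary parts are $O(h)$.

*Construction of $W_2$.* By (16), the function
$$X_1(z)=\langle W_1e(z),G_1(z)W_1e(z)\rangle-\sum_{\mathbf n}\frac{\zeta_{\mathbf n}^2}{\lambda_{\mathbf n}'-z}$$
is holomorphic in $\Omega_0$. Since $|e(z)|\le1$ on $\operatorname{supp}W_1$, the maximum principle gives $|X_1|\le h^{-C}a^2$. We claim that, for $A=A(N_1)$ large, there is $W_2$ supported in $[0,AT]^d$ and linear in $X_1$, with
$$\Big|\int W_2e(z)^2-X_1(z)\Big|\le h^{N_1}a^2\quad(z\in\Omega_1),\qquad\|W_2\|_\infty\le h^{-C(A)}a^2.\tag{17}$$

The function
$$\omega_1(z)=(\pi h)^{-1/2}\int_{|x-d|\le3.5c_1}e^{-(z-x)^2/h}dx$$
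is bounded on $\Omega_0$ and negligible on its vertical sides. On $\Omega_1$, $1-\omega_1$ is negligible. Apply Cauchy's formula to $\omega_1X_1$ on $\partial\Omega_0$, in the variable $k_*$, and discard the vertical sides. On the horizontal sides use
$$\frac1{k_*(z')-k_*(z)}=\pm2i\int_{\pm t>0}e^{2i(k_*(z)-k_*(z'))t}\,dt,$$
with the plus sign on the lower side.

Let $z\in\Omega_1$. On the lower side, $\Im(k_*(z)-k_*(z'))\ge h/100$, because $c_1K$ is small. On the upper side, $\Im(k_*(z')-k_*(z))\ge c\sqrt h$. Restricting to $-1/h\le t\le AT-1/h$ therefore causes an error of at most $h^{cA-C}a^2$. We have thus approximated $X_1$ by $\int\psi(t)e^{2ik_*(z)t}dt$, with $|\psi|\le h^{-C(A)}a^2$. The choice
$$W_2(x)=\psi(x_d-1/h)\prod_{\nu<d}1_{[0,1]}(x_\nu)\,e^{-2ik(\mu_\nu^*)x_\nu}$$
gives (17).

*Definition of $F$.* On $\Omega_1$ put
$$\mathcal T(z)=W(I+G_1(z)W)^{-1},\qquad F(z)=\tau(z)^{-1}+\langle e(z),\mathcal T(z)e(z)\rangle.$$
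Outside the discs, $\mathcal T=W-WG_1W+O(h^{-C}\|W\|_\infty^3)$. Choose $N_2$ large in terms of $N_1$ and $A$, and then choose $N$ large. By (16), (17) and Lemma 8(a),
$$F(z)=-\sum_{\mathbf n}\frac{\zeta_{\mathbf n}^2}{\lambda'_{\mathbf n}-z}+O(h^{N_1}a^2)\tag{18}$$
outside the discs.

Inside $\Delta_{\mathbf n}$, let $G_{\mathbf n}$ be $G_1$ with its $\mathbf n$-th pole term removed, and put $\mathcal T_{\mathbf n}=W(I+G_{\mathbf n}W)^{-1}$. This operator is holomorphic and symmetric, with norm at most $2\|W\|_\infty$. We have
$$\mathcal T=\mathcal T_{\mathbf n}-\frac{\mathcal T_{\mathbf n}p_{\mathbf n}\otimes\mathcal T_{\mathbf n}p_{\mathbf n}}{\lambda'_{\mathbf n}-z+\langle p_{\mathbf n},\mathcal T_{\mathbf n}p_{\mathbf n}\rangle}.$$
The denominator has exactly one zero $\lambda''_{\mathbf n}=\lambda'_{\mathbf n}+O(h^{-C}a)$, and it is simple. Integrate (18) over the circles and apply the maximum principle in $\Omega_1$. This gives
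$$F(z)=X(z)-\sum_{\lambda_{\mathbf n}\in\Omega_1}\frac{\rho_{\mathbf n}}{\lambda''_{\mathbf n}-z},\qquad\rho_{\mathbf n}=\zeta_{\mathbf n}^2+O(h^{N_1}a^2),\qquad|X|\le h^{N_1-C}a^2,\tag{19}$$
with $X$ holomorphic in $\Omega_1$. All these objects depend continuously on $\zeta$. The exponent $C$ depends only on $d$, so we may fix $N_1=C+1$.

#### 4.1.5 From zeros to eigenvalues

Let $x_0\in\sigma m^{1-d}\mathbb Z$ be nearest to $d$. We apply Lemma 1 in the variable $u=(z-x_0+ih/2)/h$, with
$$R=c_1/h,\qquad s=\sigma m^{1-d}/h\asymp h^{d-1}\ell^{-d}.$$
The sequence $Z'$ satisfies its density assumption if $c_2$ is small. By Lemma 6(b), suitable poles $u_v$ occur among the $\lambda''_{\mathbf n}$.

We obtain continuous functions $\rho^*_{\mathbf n}(\zeta)=O(ha^2)$, equal to zero at the unused poles, such that $X-\sum\rho_{\mathbf n}^*/(\lambda''_{\mathbf n}-z)$ vanishes on $Z'$.

By (19), the map $\zeta\mapsto(\rho_{\mathbf n}-\rho_{\mathbf n}^*)$ differs from $\zeta\mapsto(\zeta_{\mathbf n}^2)$ by less than $a^2/2$ in the maximum norm. The latter map has norm $a^2$ on the boundary of the polydisc, and it has nonzero Brouwer degree. So $\rho=\rho^*$ for some $\zeta$. For this $\zeta$, the function $F$ vanishes on $Z'$.

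Put $V=V_0+W$. The points of $Z'$ lie outside the discs, so near each of them
$$u(z)=-(H_{V_0}-idKh-z)^{-1}\mathcal T(z)e(z)$$
is holomorphic. The identity $\mathcal T+WG_1\mathcal T=W$ gives
$$(H_V-idKh-z)u(z)=-\tau(z)F(z)\,We(z).$$
At a zero of $F$ we have $\langle e,\mathcal Te\rangle=-1/\tau\ne0$, and hence $u\ne0$. At a zero of order $j$, the first $j$ Taylor coefficients of $u$ therefore form a Jordan chain. Thus $Z\subset\sigma_d(H_V)$.

The geometric multiplicities are one, because $I+GW$ is a rank-one perturbation of the invertible operator $I+G_1W$. All parameters now depend only on $d$, so $V$ has the asserted size and support. This proves Lemma 4. ∎

### 4.2 Proof of Theorem 3

For dyadic $E,t$ put $Z_{E,t}=Z_E\cap\{t\le\delta(\lambda)<2t\}$. This is empty unless $t\le E\le R$. We show that it can be divided into sequences realized by potentials $V_j$ with
$$\sum_j\|V_j\|_p^p\le Ct^{p-1}N_{Z_E}(t)+CE^{p-d/2}(t/E)^{p-d}\log^d(2E/t).\tag{20}$$
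This estimate holds for every $p>\frac d2$.

Suppose first that $t/E$ is small. Then $Z_{E,t}$ is covered by boundedly many images of rectangles (5), with $h\asymp t/E$, under complex conjugation and dilations by factors comparable to $E$. After rescaling, each strip of width $h$ contains at most $n=CE^{d/2-1}N_{Z_E}(t)$ points.

Order the points of one rectangle by real part, and distribute them cyclically into $\lceil n/\lfloor c_2h^{1-d}\ell^d\rfloor\rceil$ groups. Lemma 4 applies to each group. After undoing the dilation, each potential satisfies $\|V_j\|_p^p\le CE^{p-d/2}h^{p-d}\ell^d$. This gives (20).

If $t/E$ is bounded below, there are at most $CE^{d/2-1}N_{Z_E}(t)$ points. By Lemma 3 and scaling, each is realized with $\|V_j\|_p^p\le CE^{p-d/2}$. Again (20) follows.

For $p>d$, the second term of (20) sums over $t\le E\le R$ to at most $CR^{p-d/2}$. Lemma 2 completes the proof. ∎

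### 4.3 Proof of Corollary 2

Every box that meets the support of $\Psi$ has $nt\asymp1$. Sufficiency of (2) therefore follows from Theorem 2 by summing over the boxes.

Conversely, assume the inequality and fix $t$. Choose any point $\lambda_n$ in each box $Q(t,n)$ that meets the support of $\Psi$, and let $Z$ consist of $M$ copies of each. By (20) and Lemma 2, there is $V$ with $Z\subset\sigma_d(H_V)$ and $\|V\|_p^p\le CMt^{p-1}+C(t)$. Thus
$$M\sum_n\Psi(\lambda_n)\le CMt^{p-1}+C(t).$$
Divide by $M$, let $M\to\infty$, and take the supremum over the chosen points. This gives (2). ∎
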